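\documentclass{amsart}
\usepackage{amsmath}
\usepackage{amssymb}

\newcommand{\dom}{\operatorname{dom}}
\newcommand{\ran}{\operatorname{ran}}
\newcommand{\Int}{\operatorname{int}}
\newcommand{\res}{{\restriction}}
\newcommand{\cc}{\mathfrak c}
\newcommand{\TT}{\mathbb T}
\newcommand{\BB}{\mathcal B}
\newcommand{\NS}{\mathrm{NS}}
\newcommand{\head}[1]{\bigskip\noindent{\bf #1}}

\title{A connected space with only Borel subsets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

Laczkovich's problem is to find a non-meager space, without isolated points
and with good separation properties, all of whose subsets are Borel. Shelah
\cite{Sh} showed that a $T_1$ example yields an inner model with a measurable
cardinal. From a measurable cardinal he forced a normal example which is
\emph{submaximal}, that is, each subset is the union of an open and a closed
set. (The corresponding equiconsistency for Baire irresolvable spaces is due
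to Kunen, Szyma\'nski and Tall \cite{KST}.) Ivanyos and Sz\'ekely \cite{IS}
recently modified that example so that all subsets are $F_\sigma$. Both spaces
are zero-dimensional. We show that the same large cardinal gives an example
which is also hereditarily paracompact and \emph{maximal connected}: it is
connected, and no strictly finer topology is.

Connectedness has been an obstacle even when category is ignored. A submaximal
space has no two disjoint dense subsets, and van Douwen asked whether an
infinite connected regular, or Tychonoff, space can have this property
\cite[Section K]{P}. Lipin \cite{Li} lists the question as open and gives
consistent examples with a weaker property. Hausdorff maximal connected spaces
were found by Simon \cite{Si} and by Guthrie, Stone and Wage \cite{GSW}. The
last three authors asked how much separation such a space can have, and in
particular whether it can be regular \cite[Problem K1]{P}. We answer both
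existence questions positively in ZFC, and show that a large cardinal becomes
necessary when one asks for normality. We also give a metrizable solution of
Laczkovich's problem. All separation axioms below include $T_1$.

\head{Theorem 1.}
{\sl If one of these statements is consistent with {\rm ZFC}, then so are the
other two.}
\begin{enumerate}
\item {\sl Some cardinal is measurable.}
\item {\sl Some infinite connected normal space is submaximal.}
\item {\sl Some infinite maximal connected space is Baire, submaximal,
perfectly normal and hereditarily paracompact, and all its subsets are
$F_\sigma$.}
\end{enumerate}

\head{Theorem 2.}
{\sl In {\rm ZFC} there is a submaximal, maximal connected Tychonoff space of
cardinality $\cc$, all of whose subsets are $F_\sigma$.}

\head{Theorem 3.}
{\sl If one of these statements is consistent with {\rm ZFC}, then so are the
other two.}
\begin{enumerate}
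\item {\sl There are infinitely many Woodin cardinals.}
\item {\sl Some non-meager first countable $T_1$ space of size $\aleph_1$ has
no isolated points and has only Borel subsets.}
\item {\sl Some metrizable Baire space of size $\aleph_1$ has no isolated
points, and each of its subsets is the union of a $G_\delta$ and an $F_\sigma$.}
\end{enumerate}

\medskip
The cardinalities in Theorems 2 and 3 are the least possible. In Theorem 3 one
cannot make all subsets $G_\delta$: a metrizable space without isolated points
has a meager dense subset, and if that set is $G_\delta$ the space is meager.
We do not determine the consistency strength of a metrizable example of
unrestricted size.

Several ideas are borrowed. The ideal in Theorem 1 is of the kind that Kunen
\cite{K} used for maximal independent families, and changing independent
generators on sets of the ideal is the device of \cite{Sh}. Recursive changes
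of coordinates were used in \cite{JSS,Li} to produce submaximal dense subspaces
of cubes. Putting one ultrafilter on each side of a cut point comes from
\cite{GSW,Si}, and we begin with a version of this for trees.

Let $\mu,\theta$ be infinite cardinals, $T={}^{<\theta}\mu$, and
$X=T\setminus\{\emptyset\}$. For $t\in T$ put
\[
 W_t=\{x\in X:t\subsetneq x\},\qquad W'_t=\{x\in X:t\not\subseteq x\}.
\]
A subset of $X$ is \emph{cofinal} if it meets every $W_t$. Given a topology
$\rho$ on $X$, let $\tau$ be generated by $\rho$ and all the sets $W_t,W'_t$.
Finitely many of the latter exclude only finitely many immediate successors of
a common point. Hence
\begin{equation}\label{base}
 \text{if $x\in N\in\tau$, then $W_t\cap R\subseteq N$ for some
 $t\supseteq x$ and some $R$ with $x\in R\in\rho$.}
\end{equation}
Call a set \emph{thin} if its $\tau$-interior is empty.

\head{Lemma.}
{\sl Suppose that the following hold.}
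\begin{itemize}
\item[(A)] {\sl Thin sets are $\tau$-closed.}
\item[(B)] {\sl For $x\in X$ and $i<2$ we are given a filter $F^i_x$ of
cofinal sets which contains the $\rho$-neighborhoods of $x$.}
\item[(C)] {\sl If $\{U_0,U_1\}$ is a partition of $X$, $t^*\in T$, and no set
$W_t\cap U_i$ with $t\supseteq t^*$, $i<2$ is thin, then there are $t\in T$,
$x\in W_t$ and $R_i\in F^i_x$ such that $(W_t\cap R_i)\setminus U_i$ is thin
for both $i$.}
\end{itemize}
{\sl Then there is a submaximal, maximal connected topology
$\sigma\supseteq\tau$ in which no nonempty open set is thin.}

\head{Proof.}
For $t\in T$, extend $\{W_t\cap W'_{t^\frown\eta}:\eta<\mu\}$ to a maximal
filter $v_t$ of nonempty upward closed subsets of $X$. It contains $W_s$ if
$s\subseteq t$, and it contains the set of nodes incomparable with $s$ if
$s\not\subseteq t$. For $x\in X$ put $v^1_x=v_x$. Fix an ultrafilter on the
chain $\{s:s\subsetneq x\}$ containing its nonempty tails, and let $v^0_x$
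consist of the sets that belong to $v_s$ for almost all $s$. If two upward
closed sets have cofinal union, then by maximality each $v_t$ contains one of
them, and hence so does each $v^i_x$.

By (B), $v^i_x\cup F^i_x$ extends to an ultrafilter $u^i_x$ on $X$. It
converges to $x$ in $\tau$ and contains $P^i_x$, where $P^0_x=W'_x$ and
$P^1_x=W_x$. It contains no thin set $Z$, since $\{x\}\notin u^i_x$ and
$Z\setminus\{x\}$ is closed. So it contains the $\tau$-interior of each of its
members. Define
\[
 \sigma=\{U\subseteq X: U\in u^0_x\cap u^1_x\text{ for every }x\in U\}.
\]
This topology refines $\tau$ and has no nonempty thin open sets. It is
submaximal by (A), as $A\setminus\Int_\tau A$ is thin for every $A$.

Let $X$ be the union of disjoint sets $U_0,U_1\in\sigma$. No $x$ has both
$U_0\in u^0_x$ and $U_1\in u^1_x$, so the conclusion of (C) fails. Its
hypothesis therefore fails for every $t^*$, and the upward closed sets
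\[
 O_i=\{x\in X:W_x\setminus U_i\text{ is thin}\}
\]
have cofinal union. The set $O_i\setminus U_i$ is thin: if
$x\in N\subseteq O_i\setminus U_i$ with $N\in\tau$, then $N\cap W_x\in u^1_x$
would be a nonempty open subset of $W_x\setminus U_i$. Thus $O_i\in v^k_x$
implies $U_i\in u^k_x$, and so $x\in U_i$. Say $O_0\in v_\emptyset$. If
$O_0\in v_s$ for all $s\subsetneq x$, then $O_0\in v^0_x$, so $x\in U_0$, so
$O_1\notin v_x$, so $O_0\in v_x$. By induction $U_0=X$, and $\sigma$ is
connected.

If $A\notin\sigma$, take $x\in A$ and $i$ with $A\notin u^i_x$. Then
$N=\{x\}\cup P^{1-i}_x\cup\Int_\tau(P^i_x\setminus A)$ belongs to $\sigma$, and
$(A\cap N)\cup P^{1-i}_x=X\setminus P^i_x$. So $P^i_x$ is a nontrivial clopen
set in any topology including $\sigma\cup\{A\}$. \qed

\head{Proof of Theorem 1.}
The main task is to get (3) from (1). We may suppose that GCH holds, that
$\kappa$ is measurable, and that $j:V\to M$ is the ultrapower by a normal
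measure on $\kappa$. Let $\mathbb P$ be the Easton support iteration of length
$\kappa$ which, at each inaccessible $\nu<\kappa$, adds a function
$G_\nu:\nu^+\to\nu$ by conditions of size $<\nu$. We work in a generic
extension $V[G]$. Since $\mathbb P$ is $\kappa$-c.c.\ of size $\kappa$, we
have $\kappa^{<\kappa}=\kappa$ and $2^\kappa=\kappa^+$.

Put $\lambda=\kappa^+$, $\Lambda=[\kappa,\lambda)$, and take
$\mu=\theta=\kappa$ in the definition of $T$. Let $Q$ be the set of partial
functions $p$ from $\lambda$ to $\kappa$, of size $<\kappa$, such that
$t_p:=p\res\kappa$ belongs to $T$. For $\kappa\le\gamma\le\lambda$ let
$Q_\gamma=\{p\in Q:\dom p\subseteq\gamma\}$. The set $Q$ is dense in the
forcing used at stage $\kappa$ of $j(\mathbb P)$.

Let $H:\lambda\to\kappa$ be $Q$-generic over $V[G]$. As $\mathbb P*Q$ is
$\kappa^+$-c.c., $M[G][H]$ is closed under $\kappa$-sequences in $V[G][H]$.
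The rest of $j(\mathbb P)$ is $\kappa^+$-closed and has only
$|j(\kappa)|=\kappa^+$ maximal antichains in $M[G][H]$. So in $V[G][H]$ we can
build a generic filter for it and extend $j$ to $V[G]$, with $H$ as stage
$\kappa$ of $j(G)$; see \cite{C} for these standard facts. Fix a name for such
an extension and define, in $V[G]$,
\[
 I=\{A\subseteq X:\ \Vdash_Q H\res\kappa\notin j(A)\}.
\]
This ideal is $\kappa$-complete, and it contains $A$ whenever
$\{\dom x:x\in A\}$ is nonstationary.

For $\alpha\in\Lambda$ take $h_\alpha:\kappa\to\kappa$ in $V$ with
$j(h_\alpha)(\kappa)=\alpha$. Define $f_\alpha:X\to\kappa$ by
$f_\alpha(x)=G_\nu(h_\alpha(\nu))$, where $\nu=\dom x$, using the value $0$ if
this is undefined. Then $j(f_\alpha)(H\res\kappa)=H(\alpha)$. For $p\in Q$ put
\[
 [p]=\{x\in W_{t_p}:f_\alpha(x)=p(\alpha)\text{ for all }
 \alpha\in\Lambda\cap\dom p\}.
\]
We have $H\res\kappa\in j([p])$ exactly when $p\subseteq H$. Consequently
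\begin{equation}\label{dense}
 \text{no $[p]$ is in $I$, and every set not in $I$ includes some $[p]$
 modulo $I$.}
\end{equation}

Let $L=\kappa\cup\{\infty\}$, where the points of $\kappa$ are isolated and the
sets $\{\infty\}\cup[n,\omega)$, $n<\omega$, form a base at $\infty$. We shall
define partial functions $g_\beta$ from $X$ to $L$, for $\beta\in\Lambda$,
each equal to $f_\beta$ outside a set in $I$. Write
\[
 \langle p\rangle=\{x\in X:g_\alpha(x)=p(\alpha)\text{ for all }
 \alpha\in\Lambda\cap\dom p\}.
\]
By $\kappa$-completeness, $W_{t_p}\cap\langle p\rangle=[p]$ modulo $I$, and
$W_t\cap\langle p\rangle\notin I$ for all $t\in T$.

For subsets of $\Lambda$, ``closed'' refers to the order topology. A
\emph{fork at} $\beta\in\Lambda$ is a triple $(p,E_0,E_1)$, where
$p\in Q_\beta$ and $E_0,E_1\subseteq Q_{\beta+1}$ have size $<\kappa$, such that
\begin{itemize}
\item[(F1)] $(\Lambda\cap\dom p)\cup\{\beta\}$ is closed, and
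$t_q\subseteq t_p$ for all $q\in E_0\cup E_1$;
\item[(F2)] if $a\subseteq\Lambda$ is closed, $\beta\notin a$ and $i<2$, then
$q\res a\subseteq p$ for some $q\in E_i$.
\end{itemize}

List as $(k_\beta:\beta\in\Lambda)$ all $L$-valued functions whose domain is in
$I$. Suppose that $g_\alpha$ is defined for $\kappa\le\alpha<\beta$. There are
at most $\kappa$ forks at $\beta$. Go through them in order type at most
$\kappa$, and \emph{assign} to each $(p,E_0,E_1)$ a point of
$(W_{t_p}\cap\langle p\rangle)\setminus\dom k_\beta$ whose length exceeds the
supremum of the lengths already used at this stage. These lengths form a
nonstationary set, so the set $S_\beta$ of assigned points is in $I$. Let
$g_\beta$ be undefined on $S_\beta$, equal to $k_\beta$ on $\dom k_\beta$, and
equal to $f_\beta$ elsewhere.

A \emph{box} is a set $\bigcap_{\alpha\in a}g_\alpha^{-1}[O_\alpha]$, where
$a\subseteq\Lambda$ is closed, $|a|<\kappa$, and each $O_\alpha$ is nonempty
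and open in $L$. The boxes form a base for a topology $\rho$. Let $F^i_x$ be
generated by the boxes containing $x$ and the sets
$\bigcup_{q\in E_i}\langle q\rangle$, for all forks $(p,E_0,E_1)$ to which $x$
was assigned.

\head{Claim 1.}
{\sl The thin sets are exactly the members of $I$, and {\rm (A), (B), (C)}
hold.}

\head{Proof.}
(A) If $Z\in I$ and $x\notin Z$, some $g_\alpha$ is $0$ at $x$ and $1$ on $Z$.
So $Z$ is closed. Every box includes some $\langle p\rangle$, so by
\eqref{base} no nonempty $\tau$-open set is in $I$. Every $\langle p\rangle$
includes a box, since we can extend $p$ to the closure of $\Lambda\cap\dom p$.
So by \eqref{dense} every set not in $I$ has nonempty interior. This proves
the first assertion and (A).

\medskip
(B) Fix $i$, a box $\bigcap_{\alpha\in a}g_\alpha^{-1}[O_\alpha]$ containing
$x$, and forks $(p_m,E^m_0,E^m_1)$ at $\beta_1<\dots<\beta_n$ to which $x$ was
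assigned. As $g_{\beta_m}(x)$ is undefined, $\beta_m$ belongs neither to $a$
nor to any $\dom p_l$. So it is not in the closed set
\[
 a_m=a\cup\bigcup_{l<m}[\kappa,\beta_l]\cup
 \bigcup_{l>m}\bigl([\kappa,\beta_m]\cap\dom p_l\bigr).
\]
Choose $q_m\in E^m_i$ with $q_m\res a_m\subseteq p_m$. Then
$q_m(\alpha)=g_\alpha(x)$ for $\alpha\in a_m\cap\dom q_m$. Suppose that $l<m$
and $\alpha\in\Lambda\cap\dom q_l\cap\dom q_m$. Then $\alpha\le\beta_l$, so
$\alpha\in a_m$, so $\alpha\in\dom p_m$, so $\alpha\in a_l$. Hence
$q_l(\alpha)=q_m(\alpha)$. The functions $q_m\res\Lambda$ therefore have a
common extension $q\in Q$ with $q(\alpha)\in O_\alpha$ for all $\alpha\in a$.
The cofinal set $\langle q\rangle$ lies in all the chosen generators of
$F^i_x$.

\medskip
(C) Let $U_0,U_1,t^*$ be given. Say that $p$ \emph{forces} $i$ if
$[p]\setminus U_i\in I$, and that $p$ \emph{decides} if it forces $0$ or $1$.
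By \eqref{dense}, compatible conditions cannot force different values, and a
condition which does not force $1-i$ has an extension forcing $i$.

For $\kappa\le\gamma\le\delta\le\lambda$ and $p\in Q_\gamma$, call $(\gamma,p)$
\emph{$\delta$-good} if no extension of $p$ in $Q_\gamma$ decides, while every
extension of $p$ in $Q_\delta$ has a deciding extension in $Q_\delta$. The pair
$(\kappa,t^*)$ is $\lambda$-good. Fix the least $\delta$ for which a
$\delta$-good pair exists, and call such pairs \emph{good}. If $(\gamma,p)$ is
good, then $\gamma<\delta$ and:
\begin{itemize}
\item[(a)] $(\gamma,r)$ is good whenever $p\subseteq r\in Q_\gamma$;
\item[(b)] if $\gamma\le\gamma'<\delta$, then $(\gamma',p')$ is good for some
$p'\supseteq p$;
\item[(c)] if $p\subseteq r\in Q_\delta$ and $r$ does not force $1-i$, then
some extension of $r$ in $Q_\delta$ forces $i$.
\end{itemize}
Here (a) is immediate, and (b) holds because $(\gamma,p)$ is not
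$\gamma'$-good. For (c), take $s\supseteq r$ forcing $i$. A deciding extension
of $s\res\delta$ in $Q_\delta$ is compatible with $s$, so it forces $i$.

We now find $\varepsilon\in(\kappa,\lambda)$, a set
$\Gamma\subseteq[\kappa,\varepsilon)$ of size $<\kappa$ which is cofinal in the
ordinal $\varepsilon$, and conditions $p,q^i_\gamma\in Q_\varepsilon$ such that
\begin{equation}\label{prefork}
 q^i_\gamma\text{ forces }i\quad\text{and}\quad
 q^i_\gamma\res\gamma\subseteq p\qquad(\gamma\in\Gamma,\ i<2).
\end{equation}
Call a condition \emph{bounded} if it lies in some $Q_\gamma$ with
$\gamma<\delta$.

Suppose first that for every good $(\gamma,p)$ and each $i$, some bounded
extension of $p$ forces $i$. Start with any good $(\gamma_0,p_0)$. Given a good
$(\gamma_n,p_n)$, choose a bounded $q^0_{\gamma_n}\supseteq p_n$ forcing $0$.
By (a), choose a bounded $q^1_{\gamma_n}\supseteq q^0_{\gamma_n}\res\gamma_n$
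forcing $1$. Take $\gamma_{n+1}\in(\gamma_n,\delta)$ with both conditions in
$Q_{\gamma_{n+1}}$. By (a) and (b) there is a good $(\gamma_{n+1},p_{n+1})$
with $p_{n+1}\supseteq q^1_{\gamma_n}\res\gamma_n$. Then
$\Gamma=\{\gamma_n:n<\omega\}$, $\varepsilon=\sup\Gamma$ and
$p=\bigcup_np_n$ satisfy \eqref{prefork}.

Otherwise there are a good $(\gamma_0,p_0)$ and an $i$ such that no bounded
extension of $p_0$ forces $i$. By (c), some $r\in Q_\delta$ extends $p_0$ and
forces $i$. Since $r$ is not bounded, $\delta<\lambda$ and $\delta$ has a
cofinal subset $\Gamma\subseteq[\gamma_0,\delta)$ of size $<\kappa$. Put
$\varepsilon=\delta$ and $q^i_\gamma=r$. Starting from $r$, build an increasing
chain in $Q_\delta$ with one step for each $\gamma\in\Gamma$. If $r'$ is the
union of the chain so far, then $r'\res\gamma$ does not force $i$. By (c) it
has an extension $q^{1-i}_\gamma\in Q_\delta$ forcing $1-i$, and we continue
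with $r'\cup(q^{1-i}_\gamma\res\gamma)$. The union $p$ of the chain satisfies
\eqref{prefork}.

In either case let $\beta=\varepsilon$ if $\varepsilon$ is a limit, and
$\beta=\varepsilon-1$ otherwise. Put $E_i=\{q^i_\gamma:\gamma\in\Gamma\}$, and
extend $p\res\beta$ to $p'\in Q_\beta$ satisfying (F1). If $a$ is closed and
$\beta\notin a$, then $a\cap\varepsilon\subseteq\gamma$ for some
$\gamma\in\Gamma$. As $\gamma\le\beta$, we get $q^i_\gamma\res a\subseteq p'$.
So $(p',E_0,E_1)$ is a fork at $\beta$. Its assigned point $x$, the node
$t=t_{p'}$ and the sets $R_i=\bigcup_{q\in E_i}\langle q\rangle$ are as
required in (C), by the $\kappa$-completeness of $I$. \qed

\medskip
Give $X$ the topology $\sigma$ of the Lemma. It is submaximal and maximal
connected. The members of $I$ are closed, and they are exactly the sets with
empty interior. Hence all meager sets have empty interior, and $X$ is Baire.

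If $Z\in I$, take $\alpha$ with $g_\alpha=\infty$ on $Z$. The set
$g_\alpha^{-1}\{\infty\}$ is a $G_\delta$ and belongs to $I$, and $Z$ is
obtained from it by removing a closed set. So $Z$ is a $G_\delta$. Every set is
the union of its interior and a member of $I$, so all sets are $G_\delta$, and
therefore all are $F_\sigma$.

If $D_0,D_1$ are disjoint closed sets, take $\alpha$ with $g_\alpha=i$ on
$D_i\setminus\Int D_i$ for $i<2$. The open sets
$\Int D_i\cup(g_\alpha^{-1}\{i\}\setminus D_{1-i})$ separate $D_0$ and $D_1$.
Thus $X$ is perfectly normal.

Let $\mathcal U$ be an open cover. Take a maximal disjoint family
$\mathcal V_0$ of nonempty open sets, each inside a member of $\mathcal U$.
Then $Z=X\setminus\bigcup\mathcal V_0$ is in $I$, so some $g_\alpha$ maps $Z$
injectively into $\kappa$. Shrinking its fibers gives a disjoint open family
$\mathcal V_1$ which covers $Z$ and refines $\mathcal U$. By perfect normality,
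$\bigcup\mathcal V_i$ is the union of open sets $N_{i,n}$, $n<\omega$, whose
closures it includes. Each family $\{V\cap N_{i,n}:V\in\mathcal V_i\}$ is
discrete. A regular space in which every open cover has a $\sigma$-discrete
open refinement is paracompact, and so are its $F_\sigma$ subspaces
\cite[5.1.11, 5.1.28]{E}. This gives (3).

Statement (3) implies (2). Now take a space as in (2). It has no isolated
points, and its nowhere dense sets are closed and discrete. A normal space
which is a countable union of closed sets of covering dimension zero has
covering dimension zero \cite[7.2.1]{E}. Our space is connected, so it is not
meager. All its subsets are Borel, and the theorem of Shelah quoted at the
beginning gives an inner model with a measurable cardinal. \qed

\head{Proof of Theorem 2.}
Take $\mu=\cc$ and $\theta=\omega_1$, so that $|X|=\cc$. Put $\lambda=2^\cc$
and $\TT=\mathbb R/\mathbb Z$. Now let $L$ be the set of pairs
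$\ell=(\ell^0,\ell^1)$ of sequences in $\TT$ converging to a common limit,
written $\lim\ell$. Identify $s\in\TT$ with the pair of constant sequences with
value $s$.

Since $\cc^\omega=\cc=|L|$, the Engelking--Kar\l owicz theorem \cite{EK} gives
functions $f_\xi:\cc\to L$, $\xi<\lambda$, such that every countable partial
function $r$ from $\lambda$ to $L$ is \emph{realized} at some $\eta$, meaning
that $f_\xi(\eta)=r(\xi)$ for all $\xi\in\dom r$. Regard $f_\xi$ as a function
on $X$ by applying it to the last term of a node, with value $0$ at nodes of
limit length. Then every such $r$ is realized in every $W_t$.

In this proof a \emph{box} is a nonempty subset of $\TT^\lambda$ obtained by
restricting finitely many coordinates to open rational arcs. Let $\BB_\beta$ be
the set of boxes restricting only coordinates below $\beta$. Let
$s^{(\alpha)}\in\TT^\lambda$ have value $s$ at $\alpha$ and $0$ elsewhere. List
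as $(y_\beta,Z_\beta)$, $\beta<\lambda$, all pairs with $Z_\beta\subseteq X$
and $y_\beta\in X\setminus Z_\beta$.

At stage $\beta<\lambda$ of a recursion we choose a set $K_\beta\subseteq X$
and an index $\xi_\beta<\lambda$. For $t\in T$ and $B\in\BB_\beta$ we also
choose a point $e^\beta_{t,B}\in\TT^\lambda$ and a countable function
$q^\beta_{t,B}$. We then put
\[
 h_\beta(x)=\begin{cases}
 0&\text{if }x\in K_\beta,\\
 1/2&\text{if }x=y_\beta\notin K_\beta,\\
 f_{\xi_\beta}(x)&\text{otherwise,}
 \end{cases}
 \qquad g_\beta(x)=\lim h_\beta(x).
\]
Write $g=(g_\beta)_{\beta<\lambda}$; the set $g^{-1}[B]$ is known at stage
$\beta$ if $B\in\BB_\beta$. Let
$\Xi_\beta=\lambda\setminus\{\xi_\alpha:\alpha<\beta\}$ and
\[
 C_\beta(t)=\{0\}\cup\{e^\alpha_{t',B}+s^{(\alpha)}:
 \alpha<\beta,\ t'\supseteq t,\ B\in\BB_\alpha,\ s\in\TT\}.
\]
Note that $C_\beta(t')\subseteq C_\beta(t)$ when $t'\supseteq t$.

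A \emph{$\beta$-condition} is a countable partial function from $\Xi_\beta$ to
$L$. For $e\in\TT^\lambda$ and a $\beta$-condition $q$, call $S\subseteq X$
\emph{$(\beta,e,q)$-large} if for every countable $A\subseteq\beta$ and every
$\beta$-condition $r\supseteq q$, some $x\in S$ realizes $r$ and has
$h_\alpha(x)=e(\alpha)$ for all $\alpha\in A$. Our requirement is
\begin{equation}\label{req}
 e^\beta_{t,B}\in B\cap C_\beta(t),\quad\text{and}\quad
 W_t\setminus K_\beta\text{ is }(\beta,e^\beta_{t,B},q^\beta_{t,B})\text{-large}.
\end{equation}
It implies inductively that $e^\beta_{t,B}$ vanishes from $\beta$ on. Once it
is met, we choose $\xi_\beta\in\Xi_\beta$ outside the domains of all
$q^\alpha_{t,B}$ with $\alpha\le\beta$. This is possible as
$\cc+|\beta|<\lambda$.

\head{Claim 2.}
{\sl Suppose that the stages before $\beta\le\lambda$ are complete, and let
$t\in T$.}
\begin{enumerate}
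\item {\sl Let $\alpha<\beta$, $B\in\BB_\alpha$ and $\ell\in L$. Let
$A\subseteq\beta$ be countable and let $r\supseteq q^\alpha_{t,B}$ be a
$\beta$-condition. Then some $x\in W_t$ realizes $r$ and has
$h_\alpha(x)=\ell$ and $h_\gamma(x)=e^\alpha_{t,B}(\gamma)$ for all
$\gamma\in A\setminus\{\alpha\}$.}
\item {\sl For each $B\in\BB_\beta$ there are $e\in B\cap C_\beta(t)$ and $q$
such that $W_t$ is $(\beta,e,q)$-large.}
\end{enumerate}

\head{Proof.}
1. Extend $r$ to an $\alpha$-condition by giving $\xi_\alpha$ the value $\ell$,
and giving $\xi_\gamma$ the value $0$ for $\gamma\in A$, $\gamma>\alpha$. By
prescribing one more value, ensure that none of the countably many points
$y_\gamma$, $\gamma\in A\cup\{\alpha\}$, realizes it. Apply \eqref{req} at
stage $\alpha$ to this condition and to $A\cap\alpha$. The resulting
$x\in W_t\setminus K_\alpha$ works. Indeed, for $\gamma\in A$ above $\alpha$ we
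have $h_\gamma(x)=0$ whether or not $x\in K_\gamma$.

2. If $\beta=0$, take $e=0$ and $q=\emptyset$. Otherwise $B\in\BB_{\alpha+1}$
for some $\alpha<\beta$. Let $B'\in\BB_\alpha$ result from dropping the
restriction at $\alpha$. Choose $s$ with
$e=e^\alpha_{t,B'}+s^{(\alpha)}\in B$, and use part 1 with $\ell=s$. \qed

\medskip
We can now carry out stage $\beta$.

\emph{Case 1: for all $t\in T$ and $B\in\BB_\beta$ there are
$e\in B\cap C_\beta(t)$ and $q$ such that $W_t\setminus Z_\beta$ is
$(\beta,e,q)$-large.} Put $K_\beta=Z_\beta$ and use these witnesses in
\eqref{req}.

\emph{Case 2: this fails for some $t^*,B^*$.} Put
$K_\beta=(W_{t^*}\cap g^{-1}[B^*])\setminus Z_\beta$. Given $t$ and $B$, choose
$t'\supseteq t$ which extends $t^*$ or is incomparable with it. By Claim 2,
$W_{t'}$ is $(\beta,e,q)$-large for some $e\in B\cap C_\beta(t')$ and $q$. The
set $W_{t'}\cap K_\beta$ is not $(\beta,e,q)$-large. If it were, we would have
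$t'\supseteq t^*$ and $e\in B^*\cap C_\beta(t^*)$, and
$W_{t^*}\setminus Z_\beta$ would be $(\beta,e,q)$-large, contrary to the choice
of $t^*,B^*$. Let $A_0$ and $r_0\supseteq q$ witness that it is not. Adding
$A_0$ to each test set $A$ shows that $W_{t'}\setminus K_\beta$ is
$(\beta,e,r_0)$-large. So $e^\beta_{t,B}=e$ and $q^\beta_{t,B}=r_0$ satisfy
\eqref{req}.

This completes the recursion. By Claim 2 with $\beta=\lambda$, the sets
$C_\lambda(t)$ and $g[W_t]$ are dense in $\TT^\lambda$ for every $t$. Let
$\rho$ consist of the preimages under $g$ of open sets. We check the hypotheses
of the Lemma.

\medskip
(A) Suppose that $Z_\beta$ is thin. In Case 2, $Z_\beta$ would include the
nonempty open set $\{x\in W_{t^*}\cap g^{-1}[B^*]:g_\beta(x)\ne0\}$. So Case 1
occurred, and
\begin{equation}\label{kill}
 \text{if $Z$ is thin and $y\notin Z$, then some $g_\beta$ is $0$ on $Z$ and
 $1/2$ at $y$.}
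\end{equation}
Thus thin sets are closed, and so finite unions of thin sets are thin.

\medskip
(B) Fix a maximal filter $w$ of nonempty open subsets of $\TT^\lambda$ which
contains the open neighborhoods of $0$. Let $z^i_n(x)\in\TT^\lambda$ have as
its $\beta$-th coordinate the $n$-th term of the sequence $h_\beta(x)^i$. Then
$z^i_n(x)\to g(x)$. Let $F^i_x$ be generated by the sets $g^{-1}[V]$, where $V$
is open and $V-z^i_n(x)\in w$ for all large $n$. Such sets $V$ are nonempty,
are closed under finite intersections, and include all open neighborhoods of
$g(x)$. So (B) holds.

\medskip
(C) Given $U_0,U_1,t^*$, build increasing nodes $t_\zeta\supseteq t^*$ and
pairwise disjoint boxes $B_\zeta$ such that each
$W_{t_\zeta}\cap g^{-1}[B_\zeta]$ lies in $U_0$ or in $U_1$. In the first two
steps, use \eqref{base} to get one box for each $U_i$. These are disjoint
because every $g[W_t]$ is dense. At a later countable step let $t$ be the union
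of the earlier nodes, and let $B'$ be a box missing the earlier boxes, if there
is one. The nonempty open set $W_t\cap g^{-1}[B']$ meets some $U_i$ in a set
which is not thin. So \eqref{base} gives $t_\zeta\supseteq t$ and
$B_\zeta\subseteq B'$.

Since $\TT^\lambda$ is c.c.c., the process stops at a countable step. We obtain
a node $t$ and disjoint nonempty open sets $V_0,V_1$, with dense union, such
that $W_t\cap g^{-1}[V_i]\subseteq U_i$. Both $V_i$ depend only on a countable
set $A$ of coordinates. For $z\in\TT^\lambda$, let $\varphi(z)$ be the unique
$i$ with $V_i-z\in w$. Then $\varphi=i$ on $V_i$. Also $\varphi(z)$ depends
only on $z\res A$, because the sets $V_i-z$ do.

As $C_\lambda(t)$ is dense, $\varphi$ is not constant on it. Let $\alpha$ be
least such that $\varphi(e+s^{(\alpha)})\ne\varphi(0)$ for some $s$ and some
$e=e^\alpha_{t',B}$ with $t'\supseteq t$. Since $e\in C_\alpha(t)$, we have
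$\varphi(e)=\varphi(0)$. So $s\mapsto\varphi(e+s^{(\alpha)})$ takes both
values. The circle is connected, so the closures of the two fibers meet. Hence
there is $\ell\in L$ with
\[
 \varphi\bigl(e+(\ell^i_n)^{(\alpha)}\bigr)=i\qquad(i<2,\ n<\omega).
\]
Claim 2 gives $x\in W_{t'}\subseteq W_t$ such that every $z^i_n(x)$ agrees on
$A$ with $e+(\ell^i_n)^{(\alpha)}$. Then $g^{-1}[V_i]\in F^i_x$ for both $i$,
which proves (C).

\medskip
Let $\sigma$ be given by the Lemma. Singletons are thin by \eqref{base}, so
$\sigma$ is $T_1$. Suppose that $y\in N\in\sigma$. The $\tau$-boundary of $N$
is the union of two thin sets, its parts inside and outside $N$. Let $Z$ be
this boundary with $y$ removed, and take $g_\beta$ from \eqref{kill}. Define
$\psi(x)$ to be the distance from $g_\beta(x)$ to $0$ for $x\in N$, and put
$\psi=0$ off $N$. Then $\psi$ is continuous off the $\tau$-boundary. It is
continuous at points of $Z$ since $g_\beta$ vanishes there, and at $y$ since
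$N$ is a neighborhood of $y$. As $\psi(y)>0$, the space is Tychonoff.

Finally, \eqref{kill} puts each thin set inside a thin $G_\delta$ set
$g_\beta^{-1}\{0\}$, and the difference is closed. So thin sets are
$G_\delta$. Hence all sets are $G_\delta$, and all are $F_\sigma$. \qed

\head{Proof of Theorem 3.}
An ideal $J$ on $\omega_1$ is \emph{$\omega_1$-dense} if $P(\omega_1)/J$ has a
dense subset of size at most $\aleph_1$. By Woodin's theorem
\cite[Corollary 6.150]{W}, these are equiconsistent: there are infinitely many
Woodin cardinals; the nonstationary ideal $\NS$ on $\omega_1$ is
$\omega_1$-dense; some normal uniform ideal on $\omega_1$ is $\omega_1$-dense.
By a theorem of Taylor, ``normal'' can be replaced by ``countably complete''
in the last statement. See \cite[Section 1.1]{Lz} for both results. As noted
there, Woodin's proof of the lower bound has not appeared in full. We use that
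bound only to pass from (2) to (1).

Assume that $\NS$ is $\omega_1$-dense. We use a space of the type studied by
Stone \cite{St} and Pol \cite{Po}. The algebra $P(\omega_1)/\NS$ has density
$\aleph_1$ and collapses $\omega_1$, so $\mathrm{Col}(\omega,\omega_1)$ embeds
densely in it. For each $n$, represent by a partition of $\omega_1$ the maximal
antichain that decides the $n$-th value of the collapsing function. This gives
$x_\alpha\in{}^\omega\omega_1$, $\alpha<\omega_1$, such that the sets
\[
 S_s=\{\alpha:s\subseteq x_\alpha\}\qquad(s\in{}^{<\omega}\omega_1)
\]
are stationary, and every stationary set includes one of them modulo $\NS$.
The sets $\{\alpha:\xi\notin\ran x_\alpha\}$ and
$\{\alpha:x_\alpha(n)\ge\alpha\}$ include none of them modulo $\NS$, so they
are nonstationary. Hence $\ran x_\alpha=\alpha$ on a club $C$. Identifying
$\alpha$ with $x_\alpha$ makes $C$ a metrizable space with the sets
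$C\cap S_s$ as a base.

Nonempty open sets are stationary, so there are no isolated points. Stationary
subsets of $C$ are somewhere dense, so meager sets are nonstationary and $C$ is
Baire. For $A\subseteq C$, let $U$ be the union of the sets $C\cap S_s$ that
lie in $A$ modulo $\NS$. Then $A\setminus U\in\NS$ by density, and
$U\setminus A\in\NS$ by Fodor's lemma.

To get (3) it now suffices to show that every nonstationary $N\subseteq C$ is
$F_\sigma$. Take a club $D$ with $0\in D$ and $D\cap N=\emptyset$. Then $N$ is
the union of the sets
\[
 N_n=\{\alpha\in N:x_\alpha(n)=\max(D\cap\alpha)\}.
\]
The values of $x_\alpha(n)$ partition $C$ into clopen pieces, and each piece
meets $N_n$ in a countable set. So $N_n$ is a countable union of sets meeting
each piece at most once, and such sets are closed.

Statement (3) implies (2). Given a space as in (2), remove the closure of the
union of its meager open sets, as in \cite{Sh}. By the Banach category theorem,
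what remains is a nonempty open Baire subspace $Y$. Its points are nowhere
dense, so $|Y|=\aleph_1$ and the meager ideal of $Y$ is uniform and countably
complete. Every subset of $Y$ is open modulo this ideal, and $Y$ has a base of
size at most $\aleph_1$. So the ideal is $\omega_1$-dense, and the theorems of
Taylor and Woodin give the consistency of (1). \qed

\end{document}
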